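\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Zz}{\mathcal Z}
\newcommand{\Vv}{\mathcal V}
\newcommand{\Ww}{\mathcal W}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\zd}{{\det}_\zeta}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Determinants and quasinormal modes]{Functional determinants on conical black holes as products over quasinormal modes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the formula of Denef, Hartnoll and Sachdev, which expresses the one-loop determinant of a massive scalar field on a black hole as a product over quasinormal frequencies. The proof applies in every dimension and at every temperature, so that the Euclidean section is in general a cone along the horizon. It covers stationary black holes with analytic nondegenerate horizons and a spatially compact exterior on which the horizon generator is timelike. No spatial symmetry is assumed. The zeta regularized product and the zeta regularized determinant differ by the exponential of a locally computable polynomial in the mass. In odd spacetime dimensions they are equal unless a reflecting wall is present. We also obtain the exact order of growth of the number of quasinormal modes whenever one explicit geometric constant is nonzero.
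\end{abstract}

\maketitle

\section{Introduction}

One-loop corrections in quantum field theory are determinants of Laplace-type operators. If such an operator $\Delta$ has eigenvalues $\la_i$, its determinant is defined \cite{RS,Haw} by analytic continuation:
\[
\zeta(s,\Delta)=\sum_i\la_i^{-s},\qquad \zd\Delta=e^{-\zeta'(0,\Delta)} .
\]
The eigenvalues are seldom known, and one looks for formulas that avoid them. For ordinary differential operators it suffices to solve an initial value problem. In higher dimensions this idea has mostly been applied after a separation of variables.

Spaces with conical singularities \cite{Ch} are an important case. Bordag, Kirsten and Dowker \cite{BKD} computed determinants on the generalized cone. Kirsten, Loya and Park \cite{KLP} treated all self-adjoint extensions there, by integrating the logarithmic derivative of an entire function which vanishes on the spectrum. See \cite{Liou} for recent work on conic Riemann surfaces. One of the motivations given in \cite{KLP} is the inverse square potential that a field meets near a black hole horizon. Indeed, the Euclidean section of a black hole at inverse temperature $\beta$ is a cone along the horizon, and the dependence of the determinant on $\beta$ gives the one-loop correction to the entropy \cite{GH,Sol}. Here, however, the tip of the cone is a manifold, the metric is conical only to leading order, and the variables need not separate.

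For this problem Denef, Hartnoll and Sachdev \cite{DHS} proposed the formula
\begin{equation}\label{DHS}
\det(\Delta_\beta+m^2)=e^{\Pol}\prod_{k\in\Z}\prod_j\Big(\frac{2\pi|k|}{\beta}+iz_j\Big).
\end{equation}
The $z_j$ are the quasinormal frequencies of the Lorentzian black hole, and $\Pol$ is a local term, polynomial in the mass. They arrived at \eqref{DHS} by assuming good analytic behavior of both sides in the mass and comparing zeros. The formula has since become a standard tool. It has been checked where the frequencies are known in closed form, as for de Sitter space and the BTZ black hole \cite{DHS,CKS,ADLS}. For separable metrics it has been related to scattering phases \cite{LP} and to connection coefficients of the radial equation \cite{ABT}. Factorizations of a similar kind are theorems on hyperbolic surfaces \cite{GZ97,BJP}. We know of no proof of \eqref{DHS} for a black hole whose frequencies are not explicit. A proof has to give a meaning to the divergent product, and it has to show that the quotient of the two sides is the exponential of a polynomial. The second point is delicate, because the $z_j$ are eigenvalues of a non-self-adjoint problem and there is no control on how each of them moves with the mass.

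In this article we prove \eqref{DHS}, with both sides zeta regularized, for a class of black holes that needs no spatial symmetry. It contains the Schwarzschild--de Sitter black holes in all dimensions, and the Kerr black hole inside a suitable reflecting wall. Section~\ref{sec2} describes the class and states the results, Theorems~\ref{main} and~\ref{count}.

In Section~\ref{sec3} we construct an entire function whose zeros are the quasinormal modes. We double the exterior region and let the radial coordinate pass around the horizon in the complex plane. This contour is taken from the ``double cone'' of Saad, Shenker and Stanford \cite{SSS}, whose relation to quasinormal modes was explained by Chen, Ivo and Maldacena \cite{CIM}. On the contour the singular operator becomes a smooth elliptic one. We show that it has an invariant subspace which carries exactly the quasinormal modes, and on which it has the spectrum of the Friedrichs extension at the Matsubara frequencies. Section~\ref{sec4} contains the proof of the determinant formula. Its last step is an interchange of two regularizations, in the spirit of Lesch and Vertman \cite{LV}. Special cases and the counting of modes are treated in Section~\ref{sec5}.

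\section{Zeta functions on conical black holes and their $\zeta$-determinants}\label{sec2}

\subsection{Stationary black holes and regular singular operators}

Let $\Sigma$ be a compact connected manifold of dimension $n\ge1$ with boundary $\partial\Sigma=Y\sqcup W$. We call $Y\neq\emptyset$ the \emph{horizon} and $W$, which may be empty, the \emph{wall}. On $\R\times(\Sigma\setminus Y)$ consider the Lorentzian metric
\[
g=-V^2(dt+\vartheta)^2+h ,
\]
where $h$ is a Riemannian metric, $V$ a real function and $\vartheta$ a real one-form, all smooth on $\Sigma$. We make two assumptions.
\begin{enumerate}
\item[(H1)] $V>0$ on $\Sigma\setminus Y$, and $V|\vartheta|_h<1$ on $\Sigma$.
\item[(H2)] In a collar $[0,r_0)_r\times Y$,
\[
h=dr^2+h_Y(r^2),\qquad V=\kappa r\,e^{r^2w(r^2)},\qquad \vartheta=\vartheta_Y(r^2)+\vartheta_0(r^2)\,r\,dr .
\]
Here $\kappa>0$ is constant on each component of $Y$. The metric $h_Y$, the one-form $\vartheta_Y$ and the functions $w,\vartheta_0$ on $Y$ are real analytic in $x=r^2$ and $y\in Y$, up to and including $x=0$.
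\end{enumerate}
Assumption (H1) says that $\partial_t$ is timelike and that the level sets of $t$ are spacelike. Assumption (H2) is the normal form of an analytic bifurcate Killing horizon with surface gravity $\kappa$. It holds whenever $h$ and $\vartheta$ continue analytically and evenly through $Y$, $V$ continues analytically and oddly, and $|dV|$ is locally constant and nonzero on $Y$.

For example, let $g=-f\,dt^2+d\rho^2/f+\rho^2g_0$, with $f(\rho)$ analytic and $g_0$ an analytic metric on a closed manifold. Then (H1) and (H2) hold on an interval where $f>0$ that is bounded by two simple zeros of $f$, or by a simple zero and a wall. They also hold for a subextremal Kerr metric if $\partial_t$ is the generator of the event horizon and the wall lies in the region around the horizon where this generator is timelike.

The wave operator satisfies $-\Box_g(e^{\om t}\phi)=e^{\om t}L(\om)\phi$, where
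\begin{equation}\label{L}
L(\om)=-V^{-1}\dv V\nabla+\om\big(2\vartheta^\sharp+V^{-1}\dv(V\vartheta^\sharp)\big)+\om^2\big(V^{-2}-|\vartheta|^2\big).
\end{equation}
When $\vartheta=0$, a Liouville transformation turns the leading part of $L(\om)$ at $Y$ into the regular singular operator
\[
-\partial_r^2+\frac{\om^2/\kappa^2-1/4}{r^2}+\Delta_{h_Y(0)} .
\]
In $L^2(\Sigma,Vdv_h)$, and for $\phi\in C_c^\infty(\Sigma\setminus\partial\Sigma)$,
\begin{equation}\label{form}
\langle L(\om)\phi,\phi\rangle=\mathfrak a(\phi)+2i\om\,\mathfrak b(\phi)+\om^2\mathfrak c(\phi),
\end{equation}
with
\[
\mathfrak a=\|\nabla\phi\|^2,\qquad \mathfrak b=\Im\langle\vartheta^\sharp\phi,\phi\rangle,\qquad \mathfrak c=\langle(V^{-2}-|\vartheta|^2)\phi,\phi\rangle .
\]
By (H1), $\mathfrak c$ is comparable to $\|\phi/V\|^2$ and $\mathfrak b^2\le C\mathfrak a\mathfrak c$. So for real $\om$ the form \eqref{form} is sectorial, uniformly in $\om$, and $L(\om)$ will denote its Friedrichs extension. This includes the Dirichlet condition on $W$. The resolvent is compact, by Rellich's theorem applied in the collar to rotation invariant functions on a disc times $Y$. Since $L(\om)$ is real and $L(-\om)=L(\om)^*$, the operators $L(\pm\om)$ have the same eigenvalues.

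For $\beta>0$, the Euclidean section is $(\R/\beta\Z)_\tau\times\Sigma$ with the metric $V^2(d\tau+i\vartheta)^2+h$. It has cone angle $\kappa\beta$ along $Y$. In the rotating case the metric is complex, as in \cite{GH}. The Friedrichs extension of its Laplacian is
\[
\Delta_\beta=\bigoplus_{k\in\Z}L(2\pi k/\beta).
\]
For $m>0$ we put
\[
\zeta(s)=\sum_i(\la_i+m^2)^{-s},
\]
where the $\la_i$ are the eigenvalues of $\Delta_\beta$, repeated according to algebraic multiplicity. Powers are always taken with the principal branch.

\subsection{Quasinormal modes}

Shrink $r_0$, choose a smooth function $\varrho>0$ on $\Sigma\setminus Y$ which equals $r^{1/\kappa}$ in the collar, and let $v=t+\log\varrho$. Then $(v,x,y)$ are regular coordinates across the future horizon. In them $-\Box_g=P(\partial_v)$, where
\[
P(\om)=\varrho^{-\om}L(\om)\varrho^{\om}=P_0+\om P_1+\om^2P_2 .
\]
The conjugation replaces $\vartheta$ by $\vartheta-d\log\varrho$ in \eqref{L}, and the terms in $r^{-2}$ cancel. In the collar
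\begin{equation}\label{P}
P_0=-4x\partial_x^2-4\partial_x+\Delta_{h_Y(x)}+\cdots,\qquad P_1=-\frac4\kappa\,\partial_x+\cdots .
\end{equation}
The dots stand for first order operators with coefficients analytic in $(x,y)$, and $P_2$ is an analytic function of $(x,y)$.

A \emph{quasinormal mode} with exponent $\om\in\C$ is a nonzero solution
\begin{equation}\label{mode}
\Phi=e^{\om v}\sum_{i=0}^dv^iu_i
\end{equation}
of $(-\Box_g+m^2)\Phi=0$, where the $u_i$ do not depend on $v$, vanish on $W$, and are smooth on $\Sigma$ extended slightly to $x<0$. This is the usual definition; see \cite{Vasy,War}. We identify solutions which agree on $\Sigma$. The dimension of the space of solutions \eqref{mode} is the multiplicity of $\om$. We list the exponents as $\om_j$, repeated according to multiplicity; the frequencies in \eqref{DHS} are $z_j=i\om_j$. Put
\[
N(R)=\#\{j:|\om_j|\le R\},\qquad
\Zz(s)=\sum_{k\in\Z}\sum_j\Big(\frac{2\pi|k|}\beta-\om_j\Big)^{-s}.
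\]
Following \cite{Voros}, the product in \eqref{DHS} is to be understood as $e^{-\Zz'(0)}$.

\subsection{$\zeta$-determinant formul\ae}

\begin{theorem}\label{main}
Assume {\rm(H1)} and {\rm(H2)}, and let $m>0$ and $\beta>0$.
\begin{enumerate}
\item[(i)] The exponents satisfy $\Re\om_j\le0$ and $\om_j\ne0$, and $N(R)\le CR^n$ for $R\ge1$.
\item[(ii)] The series $\zeta(s)$ and $\Zz(s)$ converge for $\Re s>\frac{n+1}2$ and $\Re s>n+1$, respectively. They extend meromorphically to $\C$, they are regular at $s=0$, and $\Zz(0)=2\zeta(0)$.
\item[(iii)] We have
\begin{equation}\label{formula}
\zd(\Delta_\beta+m^2)=e^{\Pol(m^2,\beta)}\,e^{-\Zz'(0)} ,
\end{equation}
where $\Pol$ is a polynomial in $m^2$ of degree at most $\frac{n+1}2$ whose coefficients are Laurent polynomials in $\beta$. It is computed by \eqref{Thl}, \eqref{c} and \eqref{Pol} below from integrals over $\Sigma$ and $W$ of local expressions in $h$, $V$ and $\vartheta$.
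\item[(iv)] If $n$ is even and $W=\emptyset$, then $\Pol=0$.
\end{enumerate}
\end{theorem}

The regularity of $\zeta$ at zero is familiar from heat and resolvent expansions at a conical stratum \cite{BS,Fur}; we do not need those expansions. The bound in (i) was proved by J\'ez\'equel \cite{Jez}, by a different method, for even asymptotically hyperbolic manifolds with analytic ends and for Schwarzschild--de Sitter space.

The proof also gives a lower bound for $N(R)$. By (H2), the integral
\[
\Ww(s)=\int_\Sigma V^{2s-n}\,dv_h
\]
extends meromorphically, with at most simple poles at $2s=n-1,n-3,\dots$. Define
\[
\Vv=(-1)^n\frac{2\,n!}{(4\pi)^{n/2}}\,\Res_{s=0}\ \Gamma\Big(s-\frac n2\Big)\Ww(s).
\]
Up to a constant, $\Vv$ is the renormalized volume of the optical metric $V^{-2}h$ if $n$ is even, and the coefficient of the logarithmic divergence of this volume if $n$ is odd.

\begin{theorem}\label{count}
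For every integer $q\ge2n+3$, as $\om\to+\infty$,
\begin{equation}\label{sumrule}
\sum_j(\om-\om_j)^{-q}=\frac{(q-n-1)!}{(q-1)!}\,\Vv\,\om^{n-q}+\mathcal O(\om^{n-q-1}).
\end{equation}
If $\Vv\neq0$, then $cR^n\le N(R)\le CR^n$ for all large $R$, with $c>0$.
\end{theorem}

For the Schwarzschild and Schwarzschild--de Sitter metrics a lower bound $cR^3$ is due to Hitrik and Zworski \cite{HZ}, who use the spherical symmetry.

\section{The elliptic theory of quasinormal modes}\label{sec3}

\subsection{A contour around the horizon}

After shrinking $r_0$ once more, the coefficients in \eqref{P} are even holomorphic functions of $r$ in $|r|<r_0$, with values in $C^\infty(Y)$. Fix an even function $\chi\in C^\infty(\R)$ which is positive on $(-1,1)$, vanishes elsewhere, and satisfies $|\chi|,|\chi'|\le\frac1{10}$. For small $a\in(0,r_0/4)$ let
\[
\gamma(\sigma)=\sigma+ia\chi(\sigma/a).
\]
This curve passes above $r=0$ and is real for $|\sigma|\ge a$.

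Let $\Aa$ be the space of functions $u\in C^\infty(\Sigma)$ which, in the collar, extend to even holomorphic $C^\infty(Y)$-valued functions of $r$ on some disc $|r|<r_u$ with $r_u>2a$. Let $\Aa_0$ consist of those which vanish on $W$. The operators $P_j$ map $\Aa$ to itself.

Let $X$ be the double of $\Sigma$ along $Y$, with coordinate $\sigma\in(-r_0,r_0)$ in the doubled collar. For $u\in\Aa$ define $\tilde u\in C^\infty(X)$ by
\[
\tilde u(\sigma,y)=u(\gamma(\sigma),y)\qquad\text{for }|\sigma|\le a,
\]
and by $\tilde u=u$ on both copies of $\Sigma\setminus\{r<a\}$. Then $\widetilde{P_ju}=\tilde P_j\tilde u$, where $\tilde P_j$ is obtained by substituting $r=\gamma(\sigma)$. As $\gamma$ never vanishes, $\tilde P_j$ is a differential operator of order at most $2-j$ with smooth coefficients on $X$. In the doubled collar the principal symbol of $\tilde P_0$ is
\[
\gamma'(\sigma)^{-2}\xi^2+h_Y(\gamma(\sigma)^2)^{-1}(\eta,\eta).
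\]
If $a$ is small, its argument lies in $[-\frac\pi8,\frac\pi8]$, so $\tilde P_0$ is strongly elliptic. Consequently, for $\la\ge\la_0$ and $f\in H^2(X)\cap H^1_0(X)$,
\begin{equation}\label{ell}
\|f\|_{H^2}+\la\|f\|_{L^2}\le C\|(\tilde P_0+\la)f\|_{L^2}.
\end{equation}

From now on we identify $u$ with $\tilde u$ and drop the tildes on the operators. Define
\[
\Ee=\text{closure of $\Aa$ in }L^2(X),\qquad \Ee^2=\text{closure of $\Aa_0$ in }H^2(X).
\]
Each $P_j$ is bounded from $\Ee^2$ to $\Ee$. We regard $P(\om)$ as an operator in $\Ee$ with domain $\Ee^2$. Neither space depends on $\om$. We write $s_i$ for singular values.

\begin{lemma}\label{inv}
There are $\la_0,c_0>0$ such that $P(\om)+\la:\Ee^2\to\Ee$ is bijective for $\la\ge\la_0$ and $|\om|\le c_0\sqrt\la$. In this range its inverse $G=G(\om,\la)$ satisfies
\begin{equation}\label{sing}
s_i(G)+s_i(P_2G)\le\frac C{i^{2/n}+\la},\qquad s_i(P_1G)\le\frac C{(i^{2/n}+\la)^{1/2}} .
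\end{equation}
\end{lemma}

\begin{proof}
We begin with $\om=0$. Choose data $h^\flat,V^\flat$ on $\Sigma$ which equal $dr^2+h_Y(0)$ and $\kappa r$ for $r<4a$, and let $P^\flat$ be the corresponding operator $P_0$. The operators $\theta P_0+(1-\theta)P^\flat$, $0\le\theta\le1$, preserve $\Aa$. They satisfy \eqref{ell} uniformly, since their symbols lie in the same convex sector. By the method of continuity it is enough to prove that $P^\flat+\la$ maps $\Ee^2$ onto $\Ee$. The range is closed by \eqref{ell}, so we show that it is dense.

Let $\phi_l$ be the eigenfunctions of $\Delta_{h_Y(0)}+\la$, with eigenvalues $\eta_l^2>0$. Consider those $f\in\Aa$ which, on $r\le r_1$ for some $r_1\in(2a,4a)$, are finite linear combinations of the functions $r^{2i}\phi_l(y)$. They are dense in $\Ee$: truncate the Taylor and eigenfunction expansions of an element of $\Aa$, and join the result to that element by a cutoff in $r>r_1$.

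For such an $f$ solve $(P^\flat+\la)u=f$ on the real manifold $\Sigma$, using the Friedrichs extension. The solution is smooth away from $Y$ and vanishes on $W$. On $r\le r_1$ the same equation has a solution $u_0$ of the same polynomial form as $f$, because $\partial_r^2+r^{-1}\partial_r$ lowers the degree. The difference solves the homogeneous equation and has finite Dirichlet integral, which excludes the Bessel function $K_0$. Hence
\[
u-u_0=\sum_lb_l\,\frac{I_0(\eta_lr)}{I_0(\eta_lr_1)}\,\phi_l(y),
\]
with rapidly decreasing $b_l$. Since $|I_0(\eta r)|\le I_0(\eta r_1)$ for complex $|r|\le r_1$, the series converges on this disc with all derivatives in $y$. Thus $u\in\Aa_0$, and the range is dense.

By \eqref{ell} and interpolation, $\om P_1+\om^2P_2$ composed with $(P_0+\la)^{-1}$ has norm at most $C(|\om|\la^{-1/2}+|\om|^2\la^{-1})$. For small $c_0$ a Neumann series therefore gives bijectivity, and \eqref{ell} holds for $P(\om)$ on $\Ee^2$. So $G=(\Lambda+\la)^{-1}B$, where $\Lambda$ is a fix positive Dirichlet Laplacian on $X$ and $B:\Ee\to L^2(X)$ is uniformly bounded. The operator $P_1(\Lambda+\la)^{-1/2}$ is uniformly bounded on $L^2(X)$ as well. Weyl's law for $\Lambda$ now gives \eqref{sing}.
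\end{proof}

In particular, $P(\om)$ has compact resolvent for every $\om\in\C$.

\subsection{Return to the real manifold}

Let $U=\{r:|\Im r|<a\chi(\Re r/a)\}$. This is a neighborhood of $(-a,a)$, bounded by the arc $\gamma([-a,a])$ and its negative. For $u\in\Aa$ the maximum principle and the evenness of $u$ give
\begin{equation}\label{max}
\sup_{r\in\overline U}\|u(r)\|_{L^2(Y)}\le\sup_{|\sigma|\le a}\|u(\gamma(\sigma))\|_{L^2(Y)}\le C\|u\|_{H^1(X)} .
\end{equation}
So every element of $\Ee^2$ extends to an even continuous $L^2(Y)$-valued function on $\overline U$ which is holomorphic in $U$.

\begin{lemma}\label{restr}
Restriction to $\Sigma$ extends from $\Aa$ to a bounded map $\Ee\to L^2(\Sigma,dv_h)$. It has dense range and is injective on $\Ee^2$.
\end{lemma}

\begin{proof}
For $u\in\Aa$ the function $r\mapsto\int_Yu(r,y)\overline{u(\bar r,y)}\,dy$ is holomorphic. Its integral over $[-a,a]$, which is $\int_{-a}^a\|u(r)\|^2dr$, therefore equals its integral along $\gamma$. As $\overline{\gamma(\sigma)}=-\gamma(-\sigma)$ and $u$ is even, the latter is at most $C\|u\|^2_{L^2(X)}$. This proves boundedness. The range is dense because polynomials in $r^2$ with coefficients in $C^\infty(Y)$ are dense in $L^2$ of the collar. Finally, an element of $\Ee^2$ which vanishes on $\Sigma$ vanishes in $U$ by the identity theorem, and hence on $\partial U$.
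\end{proof}

\begin{proposition}\label{spec}
For $\om\ge0$ the operators $P(\om)$ and $L(\om)$ have the same eigenvalues, with the same algebraic multiplicities.
\end{proposition}

\begin{proof}
Put $Ju=\varrho^\om u|_\Sigma$. By Lemma~\ref{restr}, $J:\Ee\to L^2(\Sigma,Vdv_h)$ is bounded, has dense range, and is injective on $\Ee^2$. If $u\in\Aa_0$, then $Ju$ lies in the form domain of $L(\om)$. To see this, cut it off near $Y$, linearly if $\om>0$ and logarithmically if $\om=0$. Moreover $L(\om)Ju=JP(\om)u$ in the sense of distributions, so $Ju$ lies in the operator domain. Since $L(\om)$ is closed, the same holds for all $u\in\Ee^2$.

Thus $J$ intertwines the two resolvents, and so $J\Pi=\Pi'J$ for the Riesz projections $\Pi,\Pi'$ at any point. Both have finite rank. The map $J$ from the range of $\Pi$ to that of $\Pi'$ is injective because the former lies in $\Ee^2$. It is surjective because $J$ has dense range.
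\end{proof}

Take $\om=0$ here and apply Weyl's inequality to \eqref{sing}. It follows that the eigenvalues $0\le e_1\le e_2\le\cdots$ of $L(0)$ satisfy
\begin{equation}\label{weyl}
e_i+m^2\ge c\,i^{2/n}.
\end{equation}
For real $\om$ the form \eqref{form} is uniformly sectorial, and its real part dominates $L(0)+c\,\om^2$. Hence
\begin{equation}\label{schatten}
s_i\big((L(\om)+m^2)^{-1}\big)\le C(i^{2/n}+\om^2)^{-1}.
\end{equation}
By Weyl's inequality again, $\zeta(s)$ converges absolutely for $\Re s>\frac{n+1}2$.

\subsection{The implicit eigenvalue equation}

We have $(P(\om)+\la)(P_0+\la_0)^{-1}=1+K$ on $\Ee$, where
\[
K=(\om P_1+\om^2P_2+\la-\la_0)(P_0+\la_0)^{-1}.
\]
By \eqref{sing}, $K$ belongs to the Schatten class of order $n+1$. Using the regularized Fredholm determinant \cite[Ch.~9]{Simon}, set
\[
D(\om,\la)={\det}_{n+1}(1+K).
\]
This function is entire on $\C^2$. Since $\log|D|\le C\|K\|_{n+1}^{n+1}$, it has order at most $2n+2$ in $\om$.

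\begin{proposition}\label{zeros}
The zeros of $D(\,\cdot\,,m^2)$, with their multiplicities, are the exponents $\om_j$. They satisfy the assertions of Theorem~\ref{main}{\rm(i)}.
\end{proposition}

We first record some formulas that enter the proof. Fix integers
\[
p\ge n+1,\qquad q\ge2n+3 .
\]
For a derivative $\partial$ in either variable,
\[
\partial\log D=\Tr\Big[\partial K\Big((1+K)^{-1}-\sum_{i<n}(-K)^i\Big)\Big].
\]
The subtracted terms are polynomials of degree less than $2n$ in $\om$ and less than $n$ in $\la$. Therefore, wherever $G=(P(\om)+\la)^{-1}$ exists,
\begin{equation}\label{dlog}
\partial_\la^p\log D=(-1)^{p-1}(p-1)!\,\Tr G^p,\qquad
\partial_\om^q\log D=\Tr\,\partial_\om^{q-1}\big(P'(\om)G\big).
\end{equation}
Define
\[
T(\om,\la)=\Tr\,(P(\om)+m^2+\la)^{-p}.
\]
By Proposition~\ref{spec}, $P(\om)+m^2+\la$ is invertible for $\om,\la\ge0$, so $T$ is holomorphic near this closed quadrant. By \eqref{schatten} and Lidskii's theorem,
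\begin{equation}\label{TL}
T(\om,\la)=\Tr\,(L(\om)+m^2+\la)^{-p},\qquad\om,\la\ge0 .
\end{equation}
By \eqref{sing}, $T$ is also holomorphic in $\om$ on the disc $|\om|\le c_0\sqrt\la$ when $\la\ge\la_0$, and there
\begin{equation}\label{disc}
|T(\om,\la)|\le C\la^{n/2-p}.
\end{equation}

\begin{lemma}\label{trace}
Let $\om_j'$ be the zeros of $D(\,\cdot\,,m^2)$. For $\om\ge0$,
\begin{equation}\label{tf}
\sum_j(\om-\om_j')^{-q}=\frac{(-1)^q}{(q-1)!}\int_0^\infty\la^{p-1}\,\partial_\om^qT(\om,\la)\,d\la .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\om$ and let $F(\la)=\partial_\om^q\log D(\om,m^2+\la)$. By \eqref{dlog}, $F$ is a linear combination of traces of products with $i$ factors $P'(\om)G$ and $i'$ factors $P_2G$, where $i+2i'=q$. So \eqref{sing} gives $F(\la)=\mathcal O(\la^{(n-q)/2})$ as $\la\to\infty$. Cauchy's estimates and \eqref{disc} give $\partial_\om^qT=\mathcal O(\la^{(n-q)/2-p})$. Hence
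\[
F(\la)+\int_\la^\infty(\la'-\la)^{p-1}\partial_\om^qT(\om,\la')\,d\la'
\]
tends to zero. By \eqref{dlog} its $p$-th derivative vanishes, so it is identically zero. On the other hand $q$ exceeds the order of $D(\,\cdot\,,m^2)$, and Hadamard's factorization theorem gives $F(0)=(-1)^{q-1}(q-1)!\sum_j(\om-\om_j')^{-q}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{zeros}]
By \eqref{TL}, the right side of \eqref{tf} does not depend on the parameter $a$ of the contour. Hence neither do the $\om_j'$ and their multiplicities. By the theory of holomorphic Fredholm pencils \cite{GS,Mar}, the order of a zero $\om$ is the dimension of the space of solutions \eqref{mode} of $(P(\partial_v)+m^2)\Phi=0$ with all $u_i\in\Ee^2$.

Such $u_i$ are smooth on $X$ by elliptic regularity. Cauchy's formula on $\partial U$ then shows that they are holomorphic in $x$ near $x=0$, with values in $C^\infty(Y)$. By Lemma~\ref{restr} their restrictions solve the same elliptic equations on $\Sigma\setminus Y$, and are therefore smooth there. The equations persist for small $x<0$ by analyticity. So restriction maps these solutions injectively to quasinormal modes.

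For the converse we use the following theorem of Galkowski and Zworski \cite{GaZ}. Let $Q=xD_x^2+b(x,y)D_x+Q'(x,y,D_y)$ have analytic coefficients, with $Q'$ of second order and elliptic in $y$ with real principal symbol. If $u$ is smooth and $Qu$ is analytic near a point of $\{x=0\}$, then $u$ is analytic near that point. Apply this to $u_d,u_{d-1},\dots,u_0$ in turn. It shows that every quasinormal mode is analytic near $Y$. So any finite set of modes has its coefficients in $\Aa_0$ once $a$ is small enough. As the order of the zero does not depend on $a$, it equals the multiplicity of the exponent.

Suppose that $\om$ is an exponent with $\Re\om>0$ or $\om=0$, and put $\phi=\varrho^\om u_d\neq0$. Integration by parts produces no term at $Y$, and gives
\[
\mathfrak a(\phi)+m^2\|\phi\|^2+2i\om\,\mathfrak b(\phi)+\om^2\mathfrak c(\phi)=0 .
\]
This is impossible for $\om=0$. For $\Re\om>0$ we get a contradiction on dividing by $\om$ and taking real parts.

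It remains to count. Let $R$ be large, $\la=(2R/c_0)^2$, and $B(\om)=(\la-m^2)G(\om,\la)$. Then $1-B=(P(\om)+m^2)G$ is a factor of $1-B^p$. Hence $E(\om)=\det(1-B(\om)^p)$ is holomorphic on $|\om|\le2R$ and vanishes at each $\om_j$ in this disc, to at least its multiplicity. By \eqref{sing}, $\log|E|\le\|B^p\|_1\le C\la^{n/2}$. At the center,
\[
E(0)=\prod_i(1-\theta_i^p),\qquad\theta_i=\frac{\la-m^2}{\la+e_i}.
\]
We use \eqref{weyl}. The factors with $\theta_i\le\frac12$ contribute at most $2\sum\theta_i^p\le C\la^{n/2}$ to $-\log E(0)$. The others have $i\le C\la^{n/2}$, and each contributes at most $-\log(1-\theta_i)\le\log(C\la\,i^{-2/n})$. Summing, $-\log E(0)\le C\la^{n/2}$. Jensen's formula yields $N(R)\le CR^n$.
\end{proof}

For $\om\ge0$ we now have
\begin{equation}\label{dist}
|\om-\om_j|^2\ge\om^2+|\om_j|^2 .
\end{equation}
Together with the bound on $N(R)$, this shows that $\Zz(s)$ converges absolutely for $\Re s>n+1$.

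\section{Proof of Theorem \ref{main}}\label{sec4}

\subsection{Reduction to one resolvent trace}

For $\om,\la\ge0$ let
\[
\Theta(\om,\la)=\sum_{k\in\Z}T\Big(\om+\frac{2\pi|k|}\beta,\la\Big).
\]
By \eqref{TL} and Lemma~\ref{trace}, this one function contains both spectra:
\begin{align}
\sum_i(\la_i+m^2+\la)^{-p}&=\Theta(0,\la),\label{one}\\
\sum_{k,j}\Big(\om+\frac{2\pi|k|}\beta-\om_j\Big)^{-q}&=\frac{(-1)^q}{(q-1)!}\int_0^\infty\la^{p-1}\partial_\om^q\Theta(\om,\la)\,d\la .\label{two}
\end{align}
The interchanges in \eqref{two} are justified by Proposition~\ref{symbol} below. What we need is the behavior of $\Theta$ at infinity in the whole quadrant, edges included.

\subsection{Asymptotics of the resolvent trace}

Let $F(\om,\la)$ be continuous on $[0,\infty)^2$ together with all its $\om$-derivatives. We call $F$ a \emph{symbol of order $d$} if there are functions $F_0,F_1,\dots$ with the same regularity off the origin such that
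\[
F_l(c\,\om,c^2\la)=c^{d-l}F_l(\om,\la)\quad(c>0),\qquad
\partial_\om^i\Big(F-\sum_{l<M}F_l\Big)=\mathcal O\big((\om+\sqrt\la)^{d-M-i}\big)
\]
for all $i$ and $M$, as $\om+\la\to\infty$.

\begin{proposition}\label{symbol}
$T$ is a symbol of order $n-2p$. For $\om>0$ the component $T_l$ is a sum of integrals of local expressions over $\Sigma$ and $W$. It is a polynomial in $m^2$ of degree at most $l/2$, and it vanishes if $l$ is odd and $W=\emptyset$. The leading component is
\begin{equation}\label{T0}
T_0(\om,\la)=\frac{\Gamma(p-n/2)}{(4\pi)^{n/2}\Gamma(p)}\int_\Sigma\Big(\frac{\om^2}{V^2}+\la\Big)^{n/2-p}dv_h .
\end{equation}
\end{proposition}

Away from the edge $\om=0$ this will follow from a standard parametrix. Near the edge the parametrix is not uniform, because there the cone is felt. We reach the edge by analyticity.

\begin{lemma}\label{prop}
Let $f_\mu$, $\mu\ge\mu_0$, be uniformly bounded holomorphic functions on an open disc $\Omega$. Suppose that $f_\mu\sim\sum_{l\ge0}\mu^{-l}\varphi_l$ as $\mu\to\infty$, uniformly on some open disc $\Omega_1\Subset\Omega$. Then the $\varphi_l$ extend holomorphically to $\Omega$, and the expansion holds uniformly on compact subsets of $\Omega$.
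\end{lemma}

\begin{proof}
Take discs $\Omega_1\subset\Omega_2\Subset\Omega_3\Subset\Omega$. By the two constants theorem there is $\theta\in(0,1)$ such that every holomorphic $\psi$ satisfies
\begin{equation}\label{2c}
\sup_{\Omega_2}|\psi|\le\Big(\sup_{\Omega_1}|\psi|\Big)^\theta\Big(\sup_{\Omega_3}|\psi|\Big)^{1-\theta}.
\end{equation}
Suppose that $\varphi_0,\dots,\varphi_{l-1}$ have been extended, and put $g_\mu=\mu^l(f_\mu-\sum_{i<l}\mu^{-i}\varphi_i)$. Given $M$, choose numbers $b_0,\dots,b_{M-1}$ with $\sum_ib_i=1$ and $\sum_ib_i2^{-ij}=0$ for $0<j<M$. Then $\psi_\mu=\sum_ib_ig_{2^i\mu}$ equals $\varphi_l+\mathcal O(\mu^{-M})$ on $\Omega_1$ and is $\mathcal O(\mu^l)$ on $\Omega_3$. By \eqref{2c}, $\psi_{2\mu}-\psi_\mu=\mathcal O(\mu^{l-\theta M})$ on $\Omega_2$. If $\theta M>l$, the sequence $\psi_{2^j\mu_0}$ thus converges on $\Omega_2$ to a holomorphic extension of $\varphi_l$. Since $\Omega_2$ was arbitrary, all $\varphi_l$ extend to $\Omega$.

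Now \eqref{2c} gives $f_\mu-\sum_{l<M}\mu^{-l}\varphi_l=\mathcal O(\mu^{-\theta M})$ on $\Omega_2$ for every $M$. This implies the expansion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{symbol}]
\emph{Step 1.} If $\delta$ is small and $|\arg\om|\le\delta$, the real part of \eqref{form} is at least $c(\mathfrak a+|\om|^2\mathfrak c)$. For $\om\ne0$ in this sector the $L(\om)$ form a holomorphic sectorial family with a common form domain. So the right side of \eqref{TL} is holomorphic there, and it continues $T$. We expand it in the region
\begin{equation}\label{region}
|\arg\om|\le\delta,\qquad0\le\la\le A|\om|^2,\qquad|\om|\to\infty,
\end{equation}
where $A$ is any fixed number.

Let $\hat h=V^{-2}h$ be the optical metric. Near a point $(r_1,y_1)$ of the collar use the coordinates $\log(r/r_1)$ and $(y-y_1)/r_1$. In them (H2) shows that $\hat h$ has bounded geometry, and that $V$, $d\log V$ and $\vartheta$ are bounded with all covariant derivatives. For each $b\in\R$ the operator
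\[
S_b=V^{b+2}(L(\om)+m^2+\la)V^{-b}
\]
is therefore a polynomial in $\om$ and $\la$ whose coefficients are bounded with all derivatives. Its principal symbol with parameters is
\[
|\xi|_{\hat h}^2+2i\om\langle\vartheta,\xi\rangle_{\hat h}+\om^2(1-|\vartheta|_{\hat h}^2)+\la V^2 .
\]
By (H1) its real part is at least $c(|\xi|_{\hat h}^2+|\om|^2)$. By G\aa rding's inequality, $S_b$ with the Dirichlet condition on $W$ is invertible on $L^2(dv_{\hat h})$ for large $|\om|$. The same estimate holds uniformly after a further conjugation by $(V+\varepsilon)^{b'}$, and letting $\varepsilon\to0$ gives $S_{b+b'}^{-1}=V^{b'}S_b^{-1}V^{-b'}$.

Multiplication by $V^{(n+1)/2}$ is unitary from $L^2(Vdv_h)$ to $L^2(dv_{\hat h})$. It transforms $(L(\om)+m^2+\la)^{-1}$ into $VS_b^{-1}V$ with $b=\frac{n-1}2$, since multiplication by $V^b$ maps the form domain of $L(\om)$ onto $H^1_0(\hat h)$. The $p$-th power is
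\[
V^p\,S_{b_1}^{-1}\cdots S_{b_p}^{-1}\,V^p,\qquad b_i=b+2i-1-p .
\]
The usual parameter dependent parametrix \cite{Seeley,Grubb} applies to the product in the middle. By bounded geometry its construction and its error estimates are uniform over charts of unit size \cite{Shubin}. So in the collar the kernel of the product has a complete expansion on the diagonal, with remainders $\mathcal O(|\om|^{n-2p-M})$ uniformly in the point. We integrate it against $V^{2p}dv_{\hat h}=V^{2p-n}dv_h$, which is a finite measure. The rest of $\Sigma$ is compact, and contributes the usual interior and boundary terms. Thus, in the region \eqref{region},
\begin{equation}\label{exp}
T=\sum_{l<M}T_l+\mathcal O\big((|\om|+\sqrt\la)^{n-2p-M}\big),
\end{equation}
with $T_l$ local, homogeneous, and holomorphic in $\om$.

Each factor $m^2$ lowers the order by two, which gives the degree of $T_l$ in $m^2$. The leading term is
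\[
(2\pi)^{-n}\int_{T^*\Sigma}\big((\xi+i\om\vartheta)^2+\om^2V^{-2}+\la\big)^{-p}.
\]
For $\om>0$, (H1) allows us to shift the $\xi$-contour by $-i\om\vartheta$, and \eqref{T0} follows. The substitution $(\xi,\vartheta)\mapsto(-\xi,-\vartheta)$ multiplies the $l$-th term of the interior parametrix by $(-1)^l$. But reversing $\vartheta$ replaces $L(\om)$ by $L(-\om)$, which leaves $T$ unchanged. Hence $T_l=0$ for odd $l$ if $W=\emptyset$.

\emph{Step 2.} By \eqref{disc}, the functions $f_\mu(z)=\mu^{2p-n}T(z\mu,\mu^2)$ are holomorphic and uniformly bounded on $|z|<c_0$. By Step 1 they have a complete expansion in $\mu^{-1}$ on a small disc around $c_0/2$. Lemma~\ref{prop} shows that the $T_l$ extend holomorphically to $|\om|<c_0\sqrt\la$, and that \eqref{exp} holds for $|\om|\le\frac12c_0\sqrt\la$. The polynomial dependence on $m^2$ persists by analytic continuation.

If $A$ is large and $c$ is small, the two regions together contain the disc of radius $c(\om+\sqrt\la)$ about every $\om\ge0$, provided $\om+\la$ is large. Cauchy's estimates then allow us to differentiate \eqref{exp} in $\om$.
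\end{proof}

We now sum over $k$ by the Euler--Maclaurin formula. With $\alpha=2\pi/\beta$ and the Bernoulli numbers $B_{2j}$,
\[
\Theta=\frac2\alpha\int_\om^\infty T(\om',\la)\,d\om'-2\sum_{j=1}^J\frac{B_{2j}}{(2j)!}\alpha^{2j-1}\partial_\om^{2j-1}T+\mathcal O\Big(\int_\om^\infty|\partial_\om^{2J}T|\,d\om'\Big).
\]
The same holds for the $\om$-derivatives. Hence $\Theta$ is a symbol of order $n+1-2p$, with components
\begin{equation}\label{Thl}
\Theta_l=\frac2\alpha\int_\om^\infty T_l(\om',\la)\,d\om'-2\sum_{1\le j\le l/2}\frac{B_{2j}}{(2j)!}\alpha^{2j-1}\partial_\om^{2j-1}T_{l-2j}.
\end{equation}

\subsection{Computation of $\zd(\Delta_\beta+m^2)$}

Consider the double Mellin transform
\[
\Mm(s_1,s_2)=\frac{(-1)^q\,\Gamma(p)}{\Gamma(q-s_1)\Gamma(p-s_2)}\int_0^\infty\!\!\int_0^\infty\om^{q-1-s_1}\la^{p-1-s_2}\,\partial_\om^q\Theta(\om,\la)\,d\la\,d\om .
\]
It converges absolutely when $\Re s_1<q$, $\Re s_2<p$ and $\Re(s_1+2s_2)>n+1$. Recall that
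\[
\int_0^\infty\frac{u^{l-1-s}}{(z+u)^l}\,du=\frac{\Gamma(s)\Gamma(l-s)}{\Gamma(l)}z^{-s}\qquad(0<\Re s<l,\ \Re z\ge0,\ z\ne0).
\]
Applying this termwise to \eqref{two}, as \eqref{dist} permits, we get
\begin{equation}\label{M1}
\Mm(s,0)=\Gamma(s)\Zz(s),\qquad n+1<\Re s<q .
\end{equation}
If instead $s_1=0$, repeated integration by parts gives
\[
\frac{(-1)^q}{\Gamma(q)}\int_0^\infty\om^{q-1}\partial_\om^q\Theta\,d\om=\Theta(0,\la).
\]
So by \eqref{one},
\begin{equation}\label{M2}
\Mm(0,s)=\Gamma(s)\zeta(s),\qquad\tfrac{n+1}2<\Re s<p .
\end{equation}

To continue $\Mm$, put $\om=u\cos\varphi$ and $\la=u^2\sin^2\varphi$. The region $u\le1$ contributes a function holomorphic for $\Re s_1<q$, $\Re s_2<p$. In the region $u\ge1$ insert the expansion of $\Theta$. The component $\Theta_l$ contributes $C_l(s_1,s_2)/(s_1+2s_2+l-n-1)$, where
\begin{multline}\label{c}
C_l(s_1,s_2)=\frac{2(-1)^q\,\Gamma(p)}{\Gamma(q-s_1)\Gamma(p-s_2)}\\
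\times\int_0^{\pi/2}(\cos\varphi)^{q-1-s_1}(\sin\varphi)^{2p-1-2s_2}(\partial_\om^q\Theta_l)(\cos\varphi,\sin^2\varphi)\,d\varphi
\end{multline}
is holomorphic in the same set. The remainder after $M$ terms is holomorphic where, in addition, $\Re(s_1+2s_2)>n+1-M$. By \eqref{M1} and \eqref{M2}, both $\Zz$ and $\zeta$ extend meromorphically to $\C$.

Only one of the terms is singular at the origin. Writing $C_*=C_{n+1}$, we have there
\[
\Mm(s_1,s_2)=\frac{C_*(s_1,s_2)}{s_1+2s_2}+H(s_1,s_2),
\]
with $H$ holomorphic. Now $1/\Gamma(s)=s+\gamma_Es^2+\cdots$, where $\gamma_E$ is Euler's constant. So $\Zz$ and $\zeta$ are regular at zero and, with $C_*$, its derivatives and $H$ evaluated at $(0,0)$,
\begin{align*}
\Zz(0)&=C_*,&\Zz'(0)&=\gamma_EC_*+\partial_{s_1}C_*+H,\\
\zeta(0)&=\tfrac12C_*,&\zeta'(0)&=\tfrac12\gamma_EC_*+\tfrac12\partial_{s_2}C_*+H .
\end{align*}
This proves (ii). The nonlocal number $H(0,0)$ is the same in both lines, so \eqref{formula} holds with
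\begin{equation}\label{Pol}
\Pol=\Zz'(0)-\zeta'(0)=\Big(\partial_{s_1}-\frac12\partial_{s_2}+\frac{\gamma_E}2\Big)C_{n+1}(0,0).
\end{equation}
By Proposition~\ref{symbol} and \eqref{Thl}, $\Theta_{n+1}$ is a polynomial in $m^2$ of degree at most $\frac{n+1}2$ and a Laurent polynomial in $\beta$. This proves (iii). If $n$ is even, $\Theta_{n+1}$ involves only the $T_l$ with $l$ odd, and these vanish when $W=\emptyset$. This proves (iv). Part (i) was proved in Proposition~\ref{zeros}, so the proof of Theorem~\ref{main} is complete.

\section{Special cases and the number of modes}\label{sec5}

\subsection{Proof of Theorem \ref{count}}

By Lemma~\ref{trace} and Propositions~\ref{zeros} and~\ref{symbol},
\[
\sum_j(\om-\om_j)^{-q}=\frac{(-1)^q}{(q-1)!}I(0)+\mathcal O(\om^{n-q-1}),\qquad I(s)=\int_0^\infty\la^{p-1-s}\partial_\om^qT_0\,d\la .
\]
The function $I$ is holomorphic for $\frac{n-q}2<\Re s<p$. For $\frac n2<\Re s<p$ we may integrate \eqref{T0} in $\la$ before differentiating, and we find
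\[
I(s)=\frac{\Gamma(p-s)}{(4\pi)^{n/2}\Gamma(p)}\,\Gamma\Big(s-\frac n2\Big)\Ww(s)\,\partial_\om^q\om^{n-2s}.
\]
As $s\to0$,
\[
\partial_\om^q\om^{n-2s}=2s(-1)^{q-n}\,n!\,(q-n-1)!\,\om^{n-q}+\mathcal O(s^2).
\]
Analytic continuation to $s=0$ gives \eqref{sumrule}.

By \eqref{dist} and the upper bound on $N(R)$, for $\om\ge1$ and $A\ge1$ we have
\[
\Big|\sum_j(\om-\om_j)^{-q}\Big|\le N(A\om)\,\om^{-q}+CA^{n-q}\om^{n-q}.
\]
If $\Vv\ne0$, fix $A$ so large that the last term is less than half the modulus of the leading term in \eqref{sumrule}. Then $N(A\om)\ge c\,\om^n$ for large $\om$. This proves Theorem~\ref{count}.

\subsection{Spherically symmetric black holes}

For $g=-f\,dt^2+d\rho^2/f+\rho^2g_{S^2}$ we have $n=3$ and $\Ww(s)=4\pi\int f^{s-2}\rho^2d\rho$. Taking $f$ as the variable near each horizon, we obtain
\[
\Vv=-\frac2\pi\Res_{s=0}\Ww(s)=8\sum\pm\Res\frac{\rho^2d\rho}{f^2}.
\]
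The sum is over the horizons, with the sign $+$ at an outer and $-$ at an inner one.

For a Schwarzschild black hole of mass $M$ inside a wall, $\Vv=-256M^3$. Since the residue of $\Ww$ depends only on the metric near the horizon, $N(R)$ has exact order $R^3$ for a wall of any shape.

For Schwarzschild--de Sitter space, $f=1-2M/\rho-\rho^2$ has positive zeros $\rho_-<\rho_+$, and
\[
\Vv=\bigg[\frac{16\rho^3(2-3\rho^2)}{(1-3\rho^2)^3}\bigg]_{\rho_-}^{\rho_+}.
\]
This is an algebraic function of $M$ which tends to $2$ as $M\to0$. So it vanishes for at most finitely many masses. The two surface gravities differ, and no choice of $\beta$ makes the Euclidean section smooth. For this black hole, \eqref{DHS} is necessarily a statement about a determinant on a singular space.

\subsection{The two-dimensional case}

As a check, take $\Sigma=[0,\pi]$, $V=\sin r$ and $\beta=2\pi$. The spacetime is the static patch of de Sitter space, and the Euclidean section is the round $S^2$. With $\nu^2=\frac14-m^2$, the exponents are $-j-\frac12\pm\nu$ for $j\ge0$; see \cite{DHS}. Hence
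\[
\zeta(s)=\sum_l2l\,(l^2-\nu^2)^{-s},\qquad\Zz(s)=\sum_l2l\big((l+\nu)^{-s}+(l-\nu)^{-s}\big),
\]
where $l=\frac12,\frac32,\dots$. For $|\nu|<\frac12$ expand both series in powers of $\nu$. The result is $\Zz(0)=2\zeta(0)=\frac23-2m^2$. In the derivatives at zero all terms agree except the one in $\nu^2$, where the pole of the Hurwitz zeta function enters. One finds $\Pol=2\nu^2=\frac12-2m^2$, a polynomial of the degree that Theorem~\ref{main} allows.

\section{Conclusions and final remarks}

We have shown that the quasinormal frequencies of a black hole, for a given mass of the field, determine its one-loop determinant at every temperature, up to the local term \eqref{Pol}. This establishes the formula of Denef, Hartnoll and Sachdev for massive scalar fields under the assumptions (H1) and (H2). The function $D(\om,\la)$ takes over the role that the implicit eigenvalue equation plays on the generalized cone in \cite{KLP}, and its construction needs no separation of variables.

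The assumptions leave out some cases of interest. Asymptotically anti-de Sitter and asymptotically flat exteriors are covered only after a wall is inserted; without it the determinant itself needs a further renormalization at infinity. The full Kerr--de Sitter exterior has no everywhere timelike Killing field, so that $P_0$ is not elliptic. We have also treated only the Friedrichs extension, which is the one selected by regularity at the future horizon.

\end{document}
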